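\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{notation-convention}[subsection]{Notations and Conventions}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{anitem}[subsubsection]{}
\newtheorem{blank}[subsection]{}
\newcommand{\bb}{\mathbb}
\newcommand{\s}{\mathscr}
\newcommand{\pH}{{}^p\!\s H}
\newcommand{\ptau}{{}^p\tau}
\newcommand{\ST}{\overline{\mathrm{ST}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Fl}{Fl}

\begin{document}

\title{Kashiwara's Conjecture for Artin stacks and a valuative
criterion for the Decomposition Theorem}
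\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the decomposition theorem for all semi-simple holonomic
$\s D$-modules along universally closed, S-complete morphisms of Artin
stacks with affine diagonal, in particular along proper morphisms and
good moduli spaces. The proof approximates such a morphism by proper
ones, globally and in any characteristic.
\end{abstract}

\section{Introduction}

The decomposition theorem \cite{BBD} says that a proper direct image of
a semi-simple perverse sheaf is semi-simple, provided the sheaf is of
geometric origin. Kashiwara \cite{Kas} conjectured that this proviso is
unnecessary, and that the theorem holds for every semi-simple holonomic
$\s D$-module, regular or not. For varieties this is now known. The
regular case was proved analytically by Sabbah and Mochizuki, and
arithmetically by Drinfeld \cite{Dri}, with an input supplied by
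B\"ockle--Khare and Gaitsgory. The general case is due to Mochizuki
\cite{Moc}. See \cite{dC} for a discussion.

For Artin stacks, the known general results depend on weights. Sun treated
proper morphisms with finite diagonal between stacks with affine
stabilizers, for pure complexes over a finite field \cite{Sun} and for
complexes of geometric origin over $\bb C$ \cite{Sun2}. Tubach
\cite{Tub} extended mixed Hodge modules and their weights to stacks.
Kinjo \cite{Kin}, generalizing work of Davison and Meinhardt on quivers
\cite{DM}, showed that the map from a complex stack with affine diagonal
to its good moduli space preserves pure Hodge modules, although it is
usually not separated. These results leave out irregular connections, and
local systems that carry no variation of Hodge structure.

Let us explain why the usual proof does not reach such coefficients.
Semi-simplicity of a complex is not a local property. For
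$g:\bb A^2-0\to\bb P^1,$ the complex $g_*\bb C$ is
$\bb C\oplus\bb C[-1]$ over each affine line. It is not so globally,
because the cohomology of $\bb A^2-0$ has dimension 2 rather than 4.
Purity, by contrast, is local and forces a global splitting. This is
what allows Kinjo to work \'etale locally on the moduli space, where
Luna's slice theorem applies. Without weights, a global construction is
needed.

We give one under two valuative hypotheses. The first is that the
morphism is universally closed. The second, due to Alper,
Halpern-Leistner and Heinloth \cite{AHLH}, replaces separatedness. For a
discrete valuation ring $R$ with uniformizer $\pi,$ put
$$
\ST_R=\big[\Spec\big(R[s,t]/(st-\pi)\big)\big/\bb G_m\big],
$$
where $s$ and $t$ have weights $1$ and $-1.$ The complement of the point
$0=\{s=t=0\}$ consists of two copies of $\Spec R$ glued along the generic
point. We call $f:\s X\to\s Y$ \textit{S-complete} if, for every
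$\Spec R\to\s Y,$ every $\s Y$-morphism $\ST_R-0\to\s X$ extends to
$\ST_R.$ (The definition in \cite{AHLH} implies this one.) Both
hypotheses hold for

(a) proper morphisms with finite diagonal;

(b) good moduli spaces of stacks with affine diagonal;

(c) the maps $[Z/G]\to Z/\!/G$ for good quotients by reductive groups,
in any characteristic.

\noindent The first case is immediate. For the others see \cite{Alp},
\cite{MFK} and (\cite{AHLH}, 3.5).

\begin{remark}
Neither hypothesis can be dropped. The inclusion $\bb G_m\subset\bb A^1$
is S-complete, and the direct image of $\bb C$ is not semi-simple. If
$f:X\to\bb A^2$ is the plane doubled along a nodal cubic
$i:C\hookrightarrow\bb A^2,$ then $f$ is universally closed, and
$f_*\bb C=\bb C\oplus i_*i^!\bb C$ is not semi-simple. Some affineness
condition is needed as well, by Drinfeld's example $\mathrm{pt}\to BE$
with $E$ an elliptic curve (\cite{Sun}, \S1).
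\end{remark}

Our main result is the following (see (\ref{dmod}) for the notation).

\begin{theorem}\label{main}
Let $f:\s X\to\s Y$ be a universally closed, S-complete morphism between
$\bb C$-algebraic stacks of finite type with affine diagonal, and let $K$
be any semi-simple holonomic $\s D$-module on $\s X.$ Then
$$
f_*K\simeq\bigoplus_{i\in\bb Z}(\pH^if_*K)[-i],
$$
and each $\pH^if_*K$ is semi-simple. In particular, this holds if $f$ is
proper or is a good moduli space.
\end{theorem}

By the Riemann--Hilbert correspondence, this includes all semi-simple
perverse sheaves. We also remove the weights from Braden's theorem that
hyperbolic localization preserves purity \cite{Bra}; see (\ref{hyp}).
The geometric result behind (\ref{main}) is valid over any algebraically
closed field.

\begin{theorem}\label{approx}
Let $\s X$ be an integral stack of finite type with affine diagonal, and
let $f:\s X\to B$ be a universally closed, S-complete morphism to a
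separated scheme of finite type. There exist a projective birational
morphism $\s X'\to\s X,$ a vector bundle $E$ on $\s X'$ of rank $r,$ and,
denoting by $\s X_1\to\s X'$ the bundle of complete flags in $E,$ for
every $N\ge r$ an open substack
$$
\s W_N\subset\bb P_{\s X_1}(E^{\oplus N}\oplus\s O)
$$
which is proper over $B,$ has finite diagonal, and contains the bundle
$\Omega_N\subset E^{\oplus N}$ of $N$-tuples that span $E.$
\end{theorem}

The fibers of $\Omega_N\to\s X_1$ become highly connected as $N$ grows.
So in any fixed range of degrees, a direct image from $\s X_1$ is a
retract of a proper direct image. No moduli space and no local quotient
presentation is assumed. In characteristic $p$ these are not known to
exist (cf.\ \cite{AHL}, Conjecture 6.15), and (\ref{approx}) gives the
following extension of (\cite{Sun}, 1.2).

\begin{theorem}\label{fq}
Let $f:\s X_0\to\s Y_0$ be a universally closed, S-complete morphism with
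affine diagonal between $\bb F_q$-algebraic stacks of finite type, where
$\s Y_0$ has affine stabilizers. If
$K_0\in D^b_c(\s X_0,\overline{\bb Q}_\ell)$ is $\iota$-pure of weight
$w,$ then so is $f_*K_0,$ and $f_*K$ is a direct sum of shifted simple
perverse sheaves over $\overline{\bb F}_q.$
\end{theorem}

The idea of approximating by framed objects comes from \cite{DM} and
\cite{Kin}. The framed stacks in \cite{Kin} are local on the base and
have strictly semistable points, which are handled by induction. We
produce a proper stack in one global step. Stability on a stack, and the
comparison of weights along $\ST_R,$ come from \cite{Hei}, \cite{HL} and
\cite{AHLH}. We find semistable limits by minimizing a norm, in the
manner of Kempf and Ness. Our form of Chow's lemma is related to the work
of Totaro \cite{Tot} and Gross \cite{Gro} on the resolution property. It
is the reason why (\ref{main}) assumes affine diagonal, where \cite{Sun2}
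assumes only affine stabilizers.

\textbf{Organization.} In \S\ref{sec-proj} we treat projective morphisms,
where descent does work. In \S\ref{sec-chow} we prove Chow's lemma, and in
\S\ref{sec-approx} we prove (\ref{approx}). These two sections use no
sheaf theory. In \S\ref{sec-C} we prove (\ref{main}) and the result on
hyperbolic localization, and in \S\ref{sec-Fq} we prove (\ref{fq}).

\begin{notation-convention}

\begin{anitem}
Before \S\ref{sec-Fq}, stacks are of finite type over an algebraically
closed field $k$ and have affine diagonal. In \S\ref{sec-proj} and
\S\ref{sec-C} we take $k=\bb C.$ A morphism is \textit{projective} if it
is representable and proper and has a relatively ample line bundle.
Projective spaces parametrize lines. The two hypotheses of (\ref{main})
are stable under base change and under restriction to closed substacks of
the source.
\end{anitem}

\begin{anitem}\label{val}
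The letter $R$ denotes a discrete valuation ring over $k,$ with fraction
field $\bb K,$ uniformizer $\pi$ and valuation $v,$ where $v(\pi)=1.$ An
\textit{extension} $R'$ is a discrete valuation ring dominating $R.$ We
extend $v$ to its fraction field $\bb K'.$ Every $R$ has an extension
isomorphic to $\kappa[[\pi']]$ with $\kappa$ algebraically closed. For a
vector or matrix $w=(w_i)$ over $\bb K',$ we put
$$
\|w\|=-\min_iv(w_i),\qquad|w|=\max(0,\|w\|).
$$
\end{anitem}

\begin{anitem}\label{dmod}
A \textit{module} is a holonomic algebraic $\s D$-module. A
\textit{complex} is a bounded below complex with holonomic cohomology
modules $\pH^i.$ These are defined on stacks by smooth descent; see
\cite{DG}. We write $f_*$ for the de Rham direct image and $f^*$ for its
left adjoint. The functor $f_*$ commutes with smooth base change. A
complex $K$ is \textit{semi-simple} if
$K\simeq\bigoplus_i(\pH^iK)[-i]$ and all the $\pH^iK$ are semi-simple.
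\end{anitem}
\end{notation-convention}

\section{The prototype: projective morphisms}\label{sec-proj}

The analytic input of this paper is the following theorem.

\begin{theorem}\label{moc}\emph{(\cite{Moc}, 19.4.2)}
Let $h$ be a projective morphism of smooth complex varieties, $\eta$ the
class of a relatively ample line bundle, and $P$ a semi-simple module on
the source. Then the modules $\pH^ih_*P$ are semi-simple, and
$\eta^i:\pH^{-i}h_*P\to\pH^ih_*P$ is an isomorphism for $i\ge0.$
\end{theorem}

By embedding into $\bb P^m\times\bb A^n\to\bb A^n,$ this applies to any
projective morphism of schemes with affine target.

\begin{lemma}\label{formal}
(i) A complex $K$ is semi-simple if $\ptau_{\le n}K$ is so for every $n.$

(ii) If $L$ is semi-simple and $K\to L$ is injective on $\pH^i$ for
$i\le n,$ then $\ptau_{\le n}K$ is semi-simple. In particular, direct
summands of semi-simple complexes are semi-simple.

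(iii) For any morphism $f$ there is an $e$ such that
$f_*({}^pD^{\ge0})\subset{}^pD^{\ge-e}.$ If $f_*$ takes simple modules to
semi-simple complexes, then it preserves semi-simple complexes.
\end{lemma}

\begin{proof}
(i) A splitting of $\ptau_{\le i}K$ gives a map $(\pH^iK)[-i]\to K$
inducing the identity on $\pH^i.$ Take the sum of these maps.

(ii) For $i\le n,$ choose a retraction of $\pH^iL$ onto $\pH^iK.$ The
composites $\ptau_{\le n}K\to L\to(\pH^iL)[-i]\to(\pH^iK)[-i]$ give the
splitting.

(iii) On presentations one sees that
$f^*({}^pD^{\le0})\subset{}^pD^{\le e}$ for some $e.$ The first claim
follows by adjunction. Hence $\ptau_{\le n}f_*K$ depends only on
$\ptau_{\le n+e}K,$ and we apply (i).
\end{proof}

Unlike semi-simplicity of complexes, semi-simplicity of modules is local.

\begin{lemma}\label{local}
Let $u:\s U\to\s X$ be smooth and representable of relative dimension
$d,$ and let $P$ be a module on $\s X.$ If $P$ is semi-simple, so is
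$u^*P[d].$ The converse holds if $u$ is surjective.
\end{lemma}

\begin{proof}
We may assume that $\s X$ is the support of $P.$ Over a dense open
substack $j:\s V\hookrightarrow\s X,$ the map $u$ is a smooth surjection
with connected geometric fibers followed by a finite \'etale map
(\cite{LMB}, 6.8.2). Pull-back by a map of the first kind is fully
faithful on modules, with image closed under sub-quotients (as in
\cite{BBD}, 4.2.5, 4.2.6). For a finite \'etale map $g,$ both $g^*$ and
$g_*$ preserve semi-simple modules by Clifford theory, and if $g$ is
surjective every module is a summand of its image under $g_*g^*.$ So both
claims hold over $\s V.$ Since $u^*[d]$ commutes with $j_{!*},$ the first
claim follows.

For the converse, let $i$ be the complement of $j.$ The canonical map
$\pH^0i^!P\to\pH^0i^*P$ is an isomorphism, because this can be checked on
$\s U.$ Hence $P=j_{!*}j^*P\oplus i_*\pH^0i^!P,$ and we conclude by
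noetherian induction.
\end{proof}

\begin{proposition}\label{proj}\emph{(stack version of (\ref{moc}))}
Let $h:\s X'\to\s X$ be projective. Then the conclusions of (\ref{moc})
hold for $h,$ and $h_*$ preserves semi-simple complexes.
\end{proposition}

\begin{proof}
By (\ref{local}), both conclusions can be checked on an affine
presentation of $\s X.$ The class $\eta$ is defined globally, so
Deligne's criterion \cite{Del} splits $h_*P.$
\end{proof}

\begin{corollary}\label{summand}
Let $h:\s X'\to\s X$ be a projective surjection of integral stacks which
is smooth over a dense open substack of $\s X.$ Every simple module $P$
with support $\s X$ is a direct summand of $h_*K'$ for some bounded
semi-simple complex $K'.$
\end{corollary}

\begin{proof}
Choose a dense smooth open $\s V\subset\s X$ over which $h$ is smooth and
$P$ is a connection. There $h^*P$ is a shifted semi-simple module. Let
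$K'$ be its intermediate extension. Then $h_*K'$ is semi-simple, and
$\pH^0h_*K'$ contains $P$ over $\s V,$ hence everywhere.
\end{proof}

\begin{corollary}\label{proper}
If $w:\s W\to B$ is a proper morphism with finite diagonal to a separated
scheme, then $w_*$ preserves semi-simple complexes.
\end{corollary}

\begin{proof}
It suffices to treat a simple module with support $\s W.$ By
(\cite{EHKV}, 2.7) and Chow's lemma for schemes, there is a generically
finite surjection $h:W\to\s W$ from an integral scheme projective over
$B.$ It is projective and generically \'etale. Apply (\ref{summand}) to
$h$ and (\ref{proj}) to $wh.$
\end{proof}

\section{Chow's lemma for stacks with affine diagonal}\label{sec-chow}

\begin{proposition}\label{chow}
Let $\s X$ be integral. There is a projective birational morphism
$b:\s X'\to\s X,$ with $\s X'$ integral and of the form $[Z/G],$ where
$G=GL_r$ and $Z$ is a quasi-projective scheme, having the following
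properties. Let $E=[(Z\times\bb A^r)/G],$ and let $\s Q$ be the sheaf of
linear forms on $E.$

(i) Some $G$-linearized ample line bundle $\s H$ on $Z$ is relatively
ample for $b.$

(ii) $\s Q$ is a quotient of $b^*\s F$ for a coherent sheaf $\s F$ on
$\s X.$

(iii) There is a constant $C\ge1$ such that $|g^{-1}|\le C|g|$ whenever
$z\in Z(R),\ g\in G(\bb K)$ and $gz\in Z(R).$
\end{proposition}

\begin{proof}
Let $u:U\to\s X$ be a presentation by an affine scheme. Then $u$ is
affine, and $\s A=u_*\s O_U$ is a flat algebra of finite type. It is the
union of its coherent subsheaves (\cite{LMB}, 15.4). So some coherent
subsheaf $\s F$ containing $1$ generates it, and $U$ is closed in
$\Spec\Sym\s F.$ Let $\s F_d\subset\s A$ be the image of
$\Sym^{\le d}\s F.$ Choose $d$ so large that

(a) the ideal of $U$ in $\Spec\Sym\s F$ is generated in degrees $\le d;$

(b) there are sections $c_i$ of $\s F_d$ which generate the $k$-algebra
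$\Gamma(U,\s O)=\Gamma(\s X,\s A);$

(c) there are sections $\sigma_j$ of $\s F\otimes\s F_d$ which generate
the module $\Gamma(U,u^*\s F)=\Gamma(\s X,\s F\otimes\s A).$

Over a dense open substack, $\s F$ and $\s F_d$ are locally free, say of
ranks $r$ and $r'.$ Let $\s X'$ be the closure of this open substack in
the product of the Grassmannians of quotients of $\s F$ and $\s F_d$ of
these ranks. The tautological quotients $\s Q$ and $\s Q_d$ are
$b^*\s F$ and $b^*\s F_d$ modulo torsion, and
$\s H=\det\s Q\otimes\det\s Q_d$ is relatively ample. The algebra
$b^*\s A$ is flat, hence torsion-free. So we obtain maps
$$
\Sym^{\le d}\s Q\twoheadrightarrow\s Q_d\hookrightarrow b^*\s A.
$$
By (a), the scheme $U'=\s X'\times_{\s X}U$ is closed in
$E=\Spec\Sym\s Q,$ and its ideal is generated by the kernel of the first
map.

Let $Z$ be the stack of frames of $E.$ A point $z\in Z(T)$ determines a
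locally free quotient $\s Q_d$ of $\Sym^{\le d}\s O_T^r,$ sections $c_i$
of $\s Q_d,$ and sections $\sigma_j$ of $\s O_T^r\otimes\s Q_d.$ These
data define a morphism $\beta$ from $Z$ to a vector bundle over a
Grassmannian. We claim that $\beta$ is a monomorphism.

The closed subscheme $U_z=T\times_{\s X}U$ of $\bb A^r_T$ depends only on
$\beta(z),$ and it is smooth and surjective over $T.$ An automorphism of
$z$ acts trivially on $U_z,$ so it is trivial, because $U$ is a scheme
and $b$ is representable. Suppose now that $\beta(z_1)=\beta(z_2).$ It
suffices to find an isomorphism $z_1\simeq z_2$ locally on $T,$ so we may
choose a section $\xi$ of $U_{z_1}=U_{z_2}.$ It gives points
$p_1,p_2\in U(T)$ and a single evaluation map
$\xi^*:\s Q_d\to\s O_T.$ Since $c_i(p_1)=\xi^*c_i=c_i(p_2),$ we have
$p_1=p_2.$ Thus $z_1$ and $z_2$ lie over the same point
$x=u(p_1)$ of $\s X.$ The two surjections $x^*\s F\to\s O_T^r$ both send
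the generator $\sigma_j(p_1)$ to $(1\otimes\xi^*)\sigma_j,$ so they are
equal. The two surjections $x^*\s F_d\to\s Q_d$ are then equal too, as
one sees by composing with
$\Sym^{\le d}x^*\s F\twoheadrightarrow x^*\s F_d.$ Hence $z_1\simeq z_2.$

By Zariski's main theorem, $\beta$ is quasi-affine. So $Z$ is a
quasi-projective scheme, on which $\det\s Q_d$ is ample and $\det\s Q$ is
trivial. This proves (i) and (ii).

For (iii), we first show that the immersion
$$
G\times Z\to\Mat_{r\times r}\times Z\times Z,\qquad(g,z)\mapsto(g,z,gz)
$$
is closed. Suppose that $z,gz\in Z(R)$ and that $g\in G(\bb K)$ has
entries in $R.$ After extending $R,$ choose $\xi\in U_z(R)\subset R^r.$
Then $g\xi\in R^r$ lies generically in the closed subscheme $U_{gz},$
hence in $U_{gz}(R).$ So $(z,\xi)$ and $(gz,g\xi)$ are $R$-points of the
$G$-torsor $Z\times_{\s X}U\to U'.$ Their images in $U'$ agree over
$\bb K,$ hence over $R,$ since $U'$ is projective over $U$ and therefore
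separated. It follows that $g\in G(R),$ as required.

Now cover $Z\times Z$ by finitely many affine open subschemes. Over each
of them, $\det(g)^{-1}$ is a polynomial in the entries of $g$ with
regular coefficients. If $C'$ bounds the degrees of these polynomials,
then $|\det(g)^{-1}|\le C'|g|$ in the situation of (iii). Cramer's rule
gives (iii) with $C=C'+r.$
\end{proof}

\section{Approximation by proper morphisms}\label{sec-approx}

\begin{blank}\label{setup}
Let $f:\s X\to B$ be as in (\ref{approx}), and keep the notation of
(\ref{chow}). Let $\Fl$ be the variety of complete flags in $k^r.$ Fix
$N\ge r$ and put
$$
M=Z\times\Fl\times\bb P(\Mat_{r\times N}\oplus k),\qquad\s M=[M/G].
$$
Then $\s X_1=[(Z\times\Fl)/G]$ and
$\s M=\bb P_{\s X_1}(E^{\oplus N}\oplus\s O).$ The substack $\Omega_N$
corresponds to the set $M^\circ$ of points $(z,\phi,[m:1])$ with $m$ of
rank $r.$ Since $\s M\to\s X$ is projective, $\s M\to B$ is universally
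closed. By the valuative criterion, this means:
\begin{itemize}
\item[$(*)$] if $y\in M(\bb K)$ lies over an $R$-point of $B,$ then after
extending $R$ there is a $g\in G(\bb K)$ with $gy\in M(R).$
\end{itemize}
Given an equivariant embedding $M\subset\bb P(V),$ we write $\tilde y$
for a vector representing a point $y,$ and we compute $\|\cdot\|$ in a
basis of $V$ over $k.$ This function is invariant under $G(R').$ Note
that an $R$-point of $\bb P(V)$ lies in $M$ as soon as its generic and
special points do.
\end{blank}

\begin{lemma}\label{lin}
There is an equivariant embedding $M\subset\bb P(V)$ such that, with
$\s L=\s O(1),$ the following hold.

(i) $\s L$ is relatively ample for $\s M\to\s X.$

(ii) If a geometric point of $M$ is fixed by a non-trivial one-parameter
subgroup of $G,$ then it is fixed by one which acts non-trivially on the
fiber of $\s L.$

(iii) Let $y\in M(R)$ have its generic point in $M^\circ.$ There is a
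constant $c,$ equal to $0$ if $y\in M^\circ(R),$ such that
$$
\|g\tilde y\|\ge\|\tilde y\|+|g|-c
$$
for all extensions $R'$ and all $g\in G(\bb K')$ with $gy\in M(R').$
\end{lemma}

\begin{proof}
Replacing $\s H$ by a power, we may assume that it gives an equivariant
projective embedding of $Z.$ Let $\bb T\subset G$ be the diagonal torus.
Only finitely many non-trivial subtori $\bb T'$ occur as the reduced
identity component of the $\bb T$-stabilizer of a geometric point of $M.$
Indeed, in an equivariant projective embedding this stabilizer depends
only on which weight components of the point vanish.

Choose a character $\chi$ of $\bb T$ such that the line bundle $\s L_\chi$
on $\Fl$ is very ample, and such that no permutation of $\chi$ is trivial
on any $\bb T'.$ At a point fixed by $\bb T',$ this torus acts
non-trivially on $\s L_\chi,$ and it acts on $\s H$ and on $\s O(1)$
through characters from a finite set. Hence for large $a_1$ it acts
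non-trivially on $\s L_1=\s H^{a_1}\boxtimes\s L_\chi.$ Fix such an
$a_1,$ large enough that $\s L_1$ is also relatively ample for
$\s X_1\to\s X,$ and let $Z\times\Fl\subset\bb P(V_1)$ be an equivariant
embedding given by $\s L_1.$ For all large $a,$ each $\bb T'$ acts
non-trivially on $\s L=\s L_1\boxtimes\s O(a)$ at its fixed points. So
(ii) holds with
$$
V=V_1\otimes(\Mat_{r\times N}\oplus k)^{\otimes a}.
$$

By (\ref{chow}ii), $\s M$ is closed in
$\s X_1\times_{\s X}\operatorname{Proj}\Sym(\s F^{\oplus N}\oplus\s O),$
and its $\s O(1)$ comes from the second factor. So (i) holds for
\textit{every} $a\ge1.$

For (iii), write $\tilde y=w\otimes(m,1)^{\otimes a}$ with
$w\in V_1\otimes\bb K.$ The matrix of $g^{-1}$ on $V_1$ has entries which
are polynomials in the entries of $g$ and $g^{-1}.$ By (\ref{chow}iii)
there is therefore a constant $C_1,$ independent of $a$ and $y,$ with
$\|gw\|\ge\|w\|-C_1|g|.$ Let $m'$ be a right inverse of $m.$ From
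$g=(gm)m'$ we get $|gm|\ge|g|-|m'|.$ Hence
$$
\|g\tilde y\|=\|gw\|+a|gm|\ge\|\tilde y\|+(a-C_1)|g|-a(|m|+|m'|).
$$
Take $a\ge C_1+1.$ If $y\in M^\circ(R),$ then $m$ and a suitable $m'$ have
entries in $R,$ and the last term vanishes.
\end{proof}

We fix this embedding from now on.

\begin{definition}
A \textit{degeneration} of a geometric point $y$ of $M$ is a one-parameter
subgroup $\lambda$ of $G$ such that $\lim_{t\to0}\lambda(t)y$ exists
\textit{in $M.$} Let $-\mu(y,\lambda)$ be the lowest weight of $\lambda$
occurring in $\tilde y.$ We say that $y$ is \textit{semistable} if
$\mu(y,\lambda)\ge0$ for all its degenerations. We say that $y\in M(R)$
is \textit{minimal} if $\|g\tilde y\|\ge\|\tilde y\|$ for all extensions
$R'$ and all $g\in G(\bb K')$ with $gy\in M(R').$
\end{definition}

The semistable points are the geometric points of a constructible subset
$M^{ss}.$ To see this, consider the pairs $\Lambda'\subset\Lambda$ of sets
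of $\bb T$-weights of $V$ for which some cocharacter has a positive
minimum on $\Lambda,$ attained exactly on $\Lambda'.$ For each pair, the
points of $M$ whose non-zero components are indexed by $\Lambda,$ and
whose projection to the $\Lambda'$-components lies in $M,$ form a locally
closed set. The complement of $M^{ss}$ is the $G$-saturation of the union
of these finitely many sets.

\begin{lemma}\label{min-ss}
The reduction of a minimal point $y\in M(R)$ is semistable.
\end{lemma}

\begin{proof}
We may assume that $R=\kappa[[\pi]]$ with $\kappa$ algebraically closed,
and that $\|\tilde y\|=0.$ Write $\tilde y=w+\pi w'$ with
$w\in V\otimes\kappa$ and $w'\in V\otimes R.$ Suppose that $\lambda$ is a
degeneration of the reduction with $\mu<0,$ and let $w_0$ be the lowest
weight component of $w.$ Put $R'=\kappa[[\tau]]$ with $\tau^e=\pi.$ For
large $e,$ the vector $\tau^\mu\lambda(\tau)\tilde y$ is integral and
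reduces to $w_0.$ Hence $\lambda(\tau)y\in M(R')$ and
$\|\lambda(\tau)\tilde y\|=\mu/e<0,$ a contradiction.
\end{proof}

The next lemma is the only place where S-completeness is used.

\begin{lemma}\label{convex}
Let $y\in M(R)$ and $g\in G(\bb K),$ with $gy\in M(R).$ Put
$\delta=\|g\tilde y\|-\|\tilde y\|.$ Then the reduction $\bar y$ has a
degeneration $\lambda$ such that

(i) $\mu(\bar y,\lambda)\le\delta;$

(ii) if $\delta=0$ and $\lambda$ is trivial, then $g\in G(R).$
\end{lemma}

\begin{proof}
Let $A=R[s,t]/(st-\pi)$ and $\Sigma=\Spec A.$ Gluing $y$ on $\{s\ne0\}$
to $gy$ on $\{t\ne0\}$ by means of $g,$ we get a morphism
$\ST_R-0\to\s M.$ As $B$ is separated, $y$ and $gy$ have the same image
in $B(R).$ So the composite morphism to $\s X$ extends to $\ST_R.$ The
pull-back $\s M_\Sigma=\s M\times_{\s X}\Sigma$ is a projective
$\Sigma$-scheme with a $\bb G_m$-action, and it has an equivariant section
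$\sigma$ over $\Sigma-0.$ By (\ref{lin}i), for some $e\ge1$ there are
homogeneous sections $\theta_0,\dots,\theta_n$ of $\s L^e$ which embed
$\s M_\Sigma$ as a closed subscheme of $\bb P^n_\Sigma.$

Normalize $\tilde y$ so that $\|\tilde y\|=0.$ The vectors $\tilde y$ and
$\pi^\delta g\tilde y$ define invariant generators $l_1$ and $l_2$ of
$\sigma^*\s L^{-1}$ on $\{s\ne0\}$ and on $\{t\ne0\}.$ On the overlap
$l_2=\pi^\delta l_1.$ Hence
$$
l=s^\delta l_1=t^{-\delta}l_2
$$
is a homogeneous generator on all of $\Sigma-0.$ Since $\Sigma$ is normal
and $0$ has codimension 2, the functions
$f_j=\langle\theta_j,l^e\rangle$ belong to $A.$ They are homogeneous, they
have no common zero outside $0,$ and $\sigma=[f_0:\dots:f_n].$

Restrict to the axis $\{t=0\}=\Spec\kappa[s],$ where $\kappa$ is the
residue field. Let $\alpha\ge0$ be the least order of vanishing of the
$f_j$ at $s=0.$ The functions $s^{-\alpha}f_j$ extend $\sigma$
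equivariantly over the axis, and so define a morphism
$[\bb A^1_\kappa/\bb G_m]\to\s M.$ A finitely generated graded projective
$\kappa[s]$-module has a homogeneous basis. So this morphism has the form
$s\mapsto\lambda(s)\bar y$ for a degeneration $\lambda$ of $\bar y.$ In
this description $l_1$ is $\lambda(s)$ applied to the reduction of
$\tilde y,$ so $s^\mu l_1$ generates $\s L^{-1}$ along the axis. On the
other hand, $s^{-\alpha}l^e=s^{e\delta-\alpha}l_1^e$ generates
$\s L^{-e}.$ Therefore
$$
\mu(\bar y,\lambda)=\delta-\alpha/e,
$$
which proves (i).

In the situation of (ii) we get $\alpha=0.$ So some $f_j$ is non-zero at
$0,$ and $\sigma$ extends to a morphism $\ST_R\to\s M.$ The group
$\bb G_m$ acts on the fiber of $E$ at $0$ through $\lambda,$ hence
trivially. Lift a basis of this fiber to invariant sections on $\Sigma.$
They form a basis everywhere, since every non-empty closed invariant subset
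of $\Sigma$ contains $0.$ Comparing it with the frames on the two charts
gives $g\in G(R).$
\end{proof}

\begin{corollary}\label{stable}
(i) A point of $M(R)$ is minimal if and only if its reduction is
semistable.

(ii) If $y$ is semistable, then $\mu(y,\lambda)>0$ for every non-trivial
degeneration $\lambda.$
\end{corollary}

\begin{proof}
(i) Combine (\ref{min-ss}) with (\ref{convex}i), applied over each
extension of $R.$

(ii) Suppose that $y\in M(\kappa)$ and $\mu(y,\lambda)=0.$ As a point of
$M(\kappa[[\pi]]),$ $y$ is minimal by (i). The point $\lambda(\pi)y$ is
integral and $\|\lambda(\pi)\tilde y\|=\|\tilde y\|,$ so it is minimal
too. Its reduction $y_0$ is thus semistable, and it is fixed by $\lambda.$
By (\ref{lin}ii), some one-parameter subgroup $\lambda'$ fixes $y_0$ and
has $\mu(y_0,\lambda')\ne0.$ Then $\lambda'$ or its inverse contradicts
the semistability of $y_0.$
\end{proof}

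We will need the maximum principle in the following form.

\begin{lemma}\label{max}
Let $R$ be complete, let $A\supset R$ be a finitely generated domain in
which $\pi$ is not a unit, and let $0\ne p\in A[1/\pi].$ As $\varphi$
runs over all $R$-homomorphisms from $A$ to extensions of $R,$ the number
$v(\varphi(p))$ attains a minimum.
\end{lemma}

\begin{proof}
The normalization $\tilde A$ is finite over $A.$ Its local rings at the
minimal primes over $\pi$ are extensions of $R.$ Let $\nu$ be the least
valuation of $p$ in these rings, and choose $e\ge1$ with $e\nu\in\bb Z.$
Then $\pi^{-e\nu}p^e$ has no poles on $\Spec\tilde A,$ so it is integral
over $A.$ Hence $v(\varphi(p))\ge\nu$ for every $\varphi,$ with equality
for one of the local rings above.
\end{proof}

\begin{blank}
\textit{Proof of theorem (\ref{approx}).} We take $\s W_N=[M^{ss}/G].$ By
(\ref{lin}iii), a geometric point of $M^\circ,$ viewed as a constant point
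over $\kappa[[\pi]],$ is minimal. So $M^\circ\subset M^{ss}.$

\textit{Openness.} As $M^{ss}$ is constructible, it suffices to show that
if $y\in M(R)$ has semistable reduction, then its generic point is
semistable. Suppose not. After extending $R,$ the generic point has a
degeneration $\lambda$ over $\bb K$ with $\mu<0.$ Its limit
$y_0\in M(\bb K)$ is represented by the lowest weight component $w_0$ of
$\tilde y,$ and has the same image in $B$ as $y.$ By $(*)$ we may assume
that $gy_0\in M(R)$ for some $g\in G(\bb K).$ The vectors
$\pi^{n\mu}g\lambda(\pi^n)\tilde y$ converge $\pi$-adically to $gw_0.$ So
for large $n,$ the point $g\lambda(\pi^n)y$ has the same reduction as
$gy_0$ and lies in $M(R),$ and
$$
\|g\lambda(\pi^n)\tilde y\|=n\mu+\|gw_0\|.
$$
This tends to $-\infty,$ whereas $y$ is minimal by (\ref{stable}i).

\textit{Separatedness.} Let $y$ and $gy$ lie in $M^{ss}(R),$ with
$g\in G(\bb K).$ Both are minimal, so $\delta=0$ in (\ref{convex}). The
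degeneration given by that lemma is trivial by (\ref{stable}ii), and so
$g\in G(R).$ Thus the diagonal of $\s W_N$ is proper. Being affine, it is
finite.

\textit{Properness.} The stack $\s W_N$ is integral and separated, and
$\Omega_N$ is dense in it. It is therefore enough to extend $\bb K$-points
of $\Omega_N$ lying over $R$-points of $B,$ allowing extensions of $R.$
(Pass to a finite cover by a scheme (\cite{EHKV}, 2.7) and use
(\cite{EGA}, 7.3.10).) By $(*)$ we may start from a point $y\in M(R)$
whose generic point is in $M^\circ,$ with $R$ complete. By (\ref{stable}i)
it suffices to find an extension $R'$ and a $g\in G(\bb K')$ such that
$gy$ is a minimal point of $M(R').$

Let $c$ be as in (\ref{lin}iii), and choose an integer $n\ge Cc.$ Call
$g\in G(\bb K')$ \textit{admissible} if $gy\in M(R')$ and
$|g|,|g^{-1}|\le n.$ By (\ref{lin}iii) and (\ref{chow}iii), every $g$ with
$gy\in M(R')$ and $\|g\tilde y\|\le\|\tilde y\|$ is admissible. So it
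suffices to show that $\|g\tilde y\|$ attains a minimum on the admissible
elements, taken over all extensions.

Let $p_1,\dots,p_d\in\bb K[G]$ be the coordinates of $g\tilde y.$ They
generate the unit ideal. Choose forms $H_l$ on $V,$ finite in number, such
that $M=\overline M\cap\bigcup_l\{H_l\ne0\}.$ For each pair $(j,l)$ with
$p_j\ne0$ and $H_l(p)\ne0,$ let $A_{j,l}\subset\bb K(G)$ be the
$R$-algebra generated by
$$
\text{the entries of }\pi^ng\text{ and }\pi^ng^{-1},\qquad
p_1/p_j,\dots,p_d/p_j,\qquad p_j^{\deg H_l}/H_l(p).
$$
Writing $1$ as a $\bb K[G]$-linear combination of the $p_i,$ we see that
$1/p_j\in A_{j,l}[1/\pi].$ An element of $G(\bb K')$ is admissible exactly
when it is given by an $R$-homomorphism $A_{j,l}\to R'$ for some $(j,l),$
and in that case $\|g\tilde y\|=v(1/p_j(g)).$ Now apply (\ref{max}) to
those of the finitely many algebras $A_{j,l}$ in which $\pi$ is not a
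unit. \qed
\end{blank}

\section{Decomposition theorem for stacks over $\bb C$}\label{sec-C}

\begin{lemma}\label{stiefel}
Let $E$ be a vector bundle of rank $r$ on a stack, and let $\omega$ be the
projection from the bundle $\Omega_N$ of spanning $N$-tuples. For
$K\in{}^pD^{\ge0},$ the cone of $K\to\omega_*\omega^*K$ lies in
${}^pD^{>2(N-r)}.$
\end{lemma}

\begin{proof}
Locally on the base, $\Omega_N$ is a product with the variety of
$r\times N$ matrices of rank $r.$ This variety is $2(N-r)$-connected, and
the claim follows from the K\"unneth formula.
\end{proof}

\begin{proposition}\label{scheme}
If $f:\s X\to B$ is universally closed and S-complete, and $B$ is a
separated scheme, then $f_*$ preserves semi-simple complexes.
\end{proposition}

\begin{proof}
By (\ref{formal}iii) it suffices to treat a simple module $K,$ and we may
replace $\s X$ by its support. Apply (\ref{approx}), and write
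$f_1:\s X_1\to B$ and $w:\s W_N\to B$ for the projections. By
(\ref{summand}), $K$ is a summand of the direct image of a semi-simple
complex $K_1$ on $\s X_1.$ So it suffices to show that $f_{1*}K_1$ is
semi-simple. Consider the restriction maps
$$
f_{1*}K_1\longrightarrow w_*(K_1|_{\s W_N})\longrightarrow
f_{1*}\omega_*\omega^*K_1.
$$
Fix $n.$ For large $N$ the composite is an isomorphism on $\pH^i$ for
$i\le n,$ by (\ref{stiefel}) and (\ref{formal}iii). The middle term is
semi-simple by (\ref{local}) and (\ref{proper}), since $\s W_N$ is smooth
over $\s X_1$ and proper over $B.$ Hence $\ptau_{\le n}f_{1*}K_1$ is
semi-simple by (\ref{formal}ii), and we conclude by (\ref{formal}i).
\end{proof}

\begin{blank}
\textit{Proof of theorem (\ref{main}).} We may assume that $K$ is simple
with support $\s X,$ and that $\s Y$ is the reduced closure of the image
of $f.$ Apply (\ref{chow}) to $\s Y,$ obtaining $\s Y'=[Z/G]\to\s Y.$ Let
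$\s X'\subset\s X\times_{\s Y}\s Y'$ be the strict transform of $\s X.$
Then $f':\s X'\to\s Y'$ is universally closed and S-complete. By
(\ref{summand}), $K$ is a summand of the direct image of a semi-simple
complex $K'$ on $\s X'.$ By (\ref{proj}), applied to $\s Y'\to\s Y,$ it
suffices to show that $L=f'_*K'$ is semi-simple.

Let $\omega:\Omega_N\to\s Y'$ be the bundle of spanning $N$-tuples of the
standard vector bundle on $[Z/G].$ It is a separated scheme, being a
Zariski locally trivial fibration with fiber $Z$ over a Grassmannian. By
smooth base change, (\ref{local}) and (\ref{scheme}), the complex
$\omega^*L$ is semi-simple for every $N.$ So the modules $\pH^iL$ are
semi-simple by (\ref{local}), and each connecting map
$$
\partial_i:(\pH^iL)[-i]\to(\ptau_{<i}L)[1]
$$
satisfies $\omega^*\partial_i=0.$ For bounded complexes $L_1,L_2$ and
large $N,$ the map
$$
Hom(L_1,L_2)\to Hom(L_1,\omega_*\omega^*L_2)=Hom(\omega^*L_1,\omega^*L_2)
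$$
is bijective by (\ref{stiefel}). Hence $\partial_i=0$ for all $i.$ All
truncations of $L$ are therefore semi-simple, and so is $L.$ \qed
\end{blank}

\begin{remark}
Kashiwara's conjecture has two further parts. Relative hard Lefschetz for
projective morphisms of stacks is (\ref{proj}). The semi-simplicity of the
graded pieces of nearby cycles for the monodromy filtration is a statement
about modules, so it passes from varieties to stacks by (\ref{local}).
\end{remark}

We turn to hyperbolic localization. Let a linear algebraic group $H$ act
on a locally closed subvariety $Z\subset\bb P(V)$ through a representation
$V,$ and let $\lambda$ be a central one-parameter subgroup of $H.$ Let
$Z^0$ be the fixed locus of $\lambda$ and $Z^+$ its attractor, with the
maps
$$
[Z/H]\overset{p}{\longleftarrow}[Z^+/H]\overset{q}{\longrightarrow}[Z^0/H].
$$

\begin{theorem}\label{hyp}\emph{($\s D$-module version of (\cite{Bra},
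Theorem 2))}
For every semi-simple module $K$ on $[Z/H],$ the complex $q_!p^*K$ is
semi-simple.
\end{theorem}

\begin{proof}
All objects below are $H$-equivariant. Fix a weight space $V_j$ of
$\lambda,$ and let $B$ be the complement in $\bb P(V_j)$ of the boundary
$\overline Z-Z.$ The points of $\bb P(V)$ whose $V_j$-component defines a
point of $B$ form a vector bundle $\s N=\s N^+\oplus\s N^-$ over $B,$
decomposed according to the sign of the weights. The boundary is closed
and stable under $\lambda,$ so it does not meet $\s N^+.$ Thus the part of
$Z^+$ over $B$ is $\overline Z\cap\s N^+.$ Replacing $K$ by an
intermediate extension, we may assume that $Z=\s N$ and $Z^+=\s N^+.$

The Fourier transform $\Phi$ along $\s N^+$ is an equivalence from modules
on $\s N$ to modules on $\s N'=(\s N^+)^\vee\oplus\s N^-$ (\cite{KL},
\S7). If $i$ is the zero section of $\s N',$ base change shows that
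$i^*\Phi(K)$ is a shift of $q_!p^*K.$ All weights of $\lambda$ on $\s N'$
are negative. So it suffices to show that $i^*$ preserves semi-simplicity
for a bundle with this property.

Write $\s N'=\bigoplus_{n>0}\s N'_n,$ where $\s N'_n$ has weight $-n,$ and
let $e$ be a common multiple of the $n$ that occur. The power map
$\s N'\to\bigoplus_n\Sym^{e/n}\s N'_n$ is finite, and only the zero
section maps to the zero section. By (\ref{proj}) and proper base change,
we may thus assume that there is a single weight $-e.$ A simple module
supported on the zero section poses no problem. For the others, blow up the
zero section and use (\ref{summand}), (\ref{proj}) and proper base change
again. We are reduced to the case where $\s N'$ is a line bundle, and the
module is the intermediate extension $P$ of a simple module on the
complement of the zero section.

Work locally on the base, with fiber coordinate $t.$ By equivariance under
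$\lambda,$ the restriction of $P$ to $\{t\ne0\}$ is
$\bigoplus_{a=0}^{e-1}P_a\boxtimes t^{a/e},$ and the $P_a$ are semi-simple
by (\ref{local}). Hence $i^*P=P_0[1].$ So $i^*P[-1]$ is a module which is
locally semi-simple, and it is semi-simple by (\ref{local}).
\end{proof}

For example, take for $Z$ a reductive group or its Lie algebra, and for
$H$ a Levi subgroup acting by conjugation. We find that parabolic
restriction preserves the semi-simplicity of arbitrary
conjugation-equivariant holonomic $\s D$-modules.

\section{Decomposition theorem for stacks over $\bb F_q$}\label{sec-Fq}

We use the notation and the weight formalism of \cite{Sun}. In particular,
dropping the subscript $0$ means passing to $\overline{\bb F}_q,$ and
$D_{\le w}$ and $D_{\ge w}$ are as in (\cite{Sun}, 3.1). We need the
following results, for stacks with affine stabilizers.

(a) $f_!$ preserves $D^-_{\le w},$ and $f_*$ preserves $D^+_{\ge w}$
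(\cite{Sun}, 3.9).

(b) A bounded complex has weights $\le w$ (resp.\ $\ge w$) if and only if
each $\pH^i$ has weights $\le w+i$ (resp.\ $\ge w+i$) (\cite{Sun}, 3.5).

(c) A bounded $\iota$-pure complex is geometrically semi-simple
(\cite{Sun}, 3.11, 3.12).

(d) $f_!=f_*$ if $f$ is proper with finite diagonal (\cite{Ols}, 5.17).

\begin{proposition}\label{upper}
For $f$ as in (\ref{fq}), the functor $f_*$ takes $D^b_{\le w}$ into
$D^+_{\le w}.$
\end{proposition}

\begin{proof}
The claim is smooth local on $\s Y_0$ and is insensitive to finite
extensions of $\bb F_q.$ So we may assume that $\s Y_0$ is an affine
scheme, in which case $\s X_0$ has affine diagonal. We may also assume that
any given construction over $\overline{\bb F}_q$ is defined over
$\bb F_q.$ We use noetherian induction on the support of
$K_0\in D^b_{\le w},$ which we take to be all of $\s X_0.$

Apply (\ref{approx}) to the reduced irreducible components of $\s X,$ and
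let $b$ be the disjoint union of the resulting birational morphisms. The
fiber of $K_0\to b_*b^*K_0$ has smaller support, and it has weights
$\le w$ by (a). So it suffices to treat $b^*K_0,$ one component at a time.
By the projective bundle formula, $b^*K_0$ is a summand of the direct image
of its pull-back $L_0$ to the flag bundle $\s X_1.$

Fix $i.$ The analogue of (\ref{stiefel}) for the standard $t$-structure
holds with the same proof. As in (\ref{scheme}), it shows that for large
$N$ the $i$-th direct image sheaf of $L_0$ on $\s Y_0$ embeds into that of
$L_0|_{\s W_N}.$ The latter has punctual weights $\le w+i$ by (a) and (d).
\end{proof}

\begin{blank}
\textit{Proof of theorem (\ref{fq}).} The stabilizers of $\s X_0$ map to
those of $\s Y_0$ with affine kernels, so they are affine. By (a) and
(\ref{upper}), the complex $f_*K_0$ is $\iota$-pure of weight $w.$ A given
$\pH^i$ of this complex, or of its dual, can be computed from a bounded
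standard truncation, and standard truncations preserve upper bounds on
weights. So (b) shows that $\pH^if_*K_0$ is $\iota$-pure of weight $w+i.$
By (b) again, every $\ptau_{\le n}f_*K_0$ is $\iota$-pure, and by (c) it is
geometrically semi-simple. The argument of (\ref{formal}i) completes the
proof. \qed
\end{blank}

\end{document}
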